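\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\calB}{\mathcal B}
\newcommand{\calP}{\mathcal P}
\newcommand{\area}{\operatorname{area}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\para}[1]{\medskip\noindent{\bf #1}\quad}

\title{\Large\bf A nonlinear Dvoretzky theorem for $L_1$ with distortion $\tilde O(\eps^{-5/6})$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By a theorem of [Mendel--Naor, JEMS 2007], every $n$-point metric space has a subset of $n^{1-\eps}$ points that embeds into Hilbert space with distortion $O(1/\eps)$. Expanders show that this is optimal. For subsets of $L_1$, Kashin's theorem suggests that one can do better, but to our knowledge no better bound independent of $n$ was known.

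We show that for subsets of $L_1$ the distortion can be reduced to $O(\eps^{-5/6}\log^2(2/\eps))$. The proof builds an embedding under which balls have small Gaussian width, and then selects the subset by a random projection.

For sets of bounded aspect ratio we obtain the exponent $1/2$, which is optimal.
\end{abstract}

\section{Introduction}

The {\em Euclidean distortion} $c_2(X)$ of a finite metric space $(X,d)$ is the least $D$ for which some map $h:X\to\ell_2$ satisfies $d(x,y)\le\|h(x)-h(y)\|\le D\,d(x,y)$ for all $x,y\in X$. For $n$-point spaces it can be of order $\log n$. The {\em nonlinear Dvoretzky problem}, also called the {\em metric Ramsey problem}, asks how far the distortion can be reduced by passing to a large subset of $X$.

The problem was introduced by Bourgain, Figiel and Milman~\cite{BFM}. Bartal, Linial, Mendel and Naor~\cite{BLMN} proved that there is always a subset of size $n^{1-\eps}$ with distortion $O(\eps^{-1}\log(2/\eps))$, and that expanders require distortion $\Omega(1/\eps)$. Mendel and Naor~\cite{MN07} closed this gap by removing the logarithm. Naor and Tao~\cite{NT} later improved the constant.

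In the linear theory, $L_1$ has much larger Euclidean sections than a general normed space. By the theorems of Kashin~\cite{Kashin} and Garnaev--Gluskin~\cite{GG}, $\ell_1^N$ has a subspace of dimension $(1-\eps)N$ with distortion $O(\sqrt{\eps^{-1}\log(2/\eps)})$. The Hamming cube behaves in the same way: its best subsets of size $n^{1-\eps}$ have distortion $\eps^{-1/2}$ up to a logarithmic factor~\cite{BLMN}.

For general subsets of $L_1$ the known bounds are $O(1/\eps)$, which holds for all metrics, and $O(\sqrt{\log n})$, which holds for the entire set by a theorem of Chang, Naor and Ren~\cite{CNR}. The latter gives nothing when $\eps$ is fixed and $n\to\infty$. To our knowledge it has been open whether, in this regime, subsets of $L_1$ are any better than arbitrary metric spaces.

\para{Our contributions} We show that they are better by a power of $\eps$.

\begin{theorem}\label{th:main}
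For every $\eps\in(0,1)$, every $n$-point set $X\subset L_1$ has a subset $Y$ with $|Y|\ge n^{1-\eps}$ and $c_2(Y)=O(\eps^{-5/6}\log^2(2/\eps))$.
\end{theorem}

We do not determine the optimal exponent, and do not claim that it is $5/6$. We do obtain the optimal exponent when the {\em aspect ratio} of $X$ (its diameter divided by its least positive distance) is not too large.

\begin{theorem}\label{th:aspect}
If in addition $X$ has aspect ratio at most $\Lambda$, where $\Lambda\ge16$, then one can achieve $c_2(Y)=O(\eps^{-1/2}\log\Lambda\sqrt{\log\log\Lambda})$.
\end{theorem}

The cube of dimension $\Lambda=\lceil1/\eps\rceil$ requires distortion $\Omega(\eps^{-1/2})$ by~\cite{BLMN}.

The general theorems in~\cite{BLMN,MN07,NT} produce subsets that are close to ultrametrics. Such subsets cannot prove Theorem~\ref{th:main}. A subset of the line with ultrametric distortion $D$ has gaps of relative length $1/D$ at all scales, so even a long arithmetic progression needs $D=\Omega(1/\eps)$. Our proof has the following three steps.

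\smallskip\noindent
(i) We embed $X$ into $\ell_2$ so that the image of every ball has small Gaussian width. To do this we take a short random sketch of a point, decode it by a Lipschitz map, and average the result. An entropy inequality controls all scales at once.

\smallskip\noindent
(ii) We project the image to a random low-dimensional space and keep the points that land in one small ball. On these points the embedding has a small Lipschitz constant. This proves Theorem~\ref{th:aspect}.

\smallskip\noindent
(iii) We split the scales into blocks of about $T\approx\eps^{-1/3}$ levels, so that step (ii) costs distortion about $T\eps^{-1/2}$ within a block. To combine the blocks, each embedding must be made constant on small clusters. We can only afford gaps between clusters of relative size $\eps T$, but we show that the resulting jumps need only be about $\sqrt T$ times the cluster diameter. This costs distortion about $1/(\eps\sqrt T)$, and both terms equal $\eps^{-5/6}$.

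\smallskip
Several ingredients come from earlier work. The sketch is that of Kushilevitz, Ostrovsky and Rabani~\cite{KOR}. Weighting the scales by local volume growth follows the idea of measured descent~\cite{KLMN}. The entropy inequality is the telescoping argument behind the lower bound for priority encoding~\cite{PET}. Step (ii) is a metric form of the low $M^*$-estimate~\cite{PT}. The clusters are obtained by the ball carving of~\cite{CCGGP}. Step (iii) also applies the cubic $3t^2-2t^3$ to fractional cuts. This is a variant of the Mazur map that we recall from work on the metric cotype of $L_1$, and we claim no novelty for it.

\para{Other related work} The bound of~\cite{CNR} improved a theorem of Arora, Lee and Naor~\cite{ALN}, and both rest on the chaining argument of Arora, Rao and Vazirani~\cite{ARV}. We do not use these results; Theorem~\ref{th:H} below recovers the $O(\sqrt{\log n})$ bound for polynomial aspect ratio. Naor and Ren~\cite{NR} showed that finite subsets of $L_p$, $p>2$, have smaller Euclidean distortion than general metrics. The nonlinear Dvoretzky problem for Hausdorff dimension was studied in~\cite{MN13}, and metric copies of cubes inside dense subsets of the cube in~\cite{KK}.

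\section{Background: cuts, widths and partitions}

By the cut decomposition~\cite{DL}, we may assume that $X\subseteq\{0,1\}^\Omega$, where $\Omega$ is a finite set with positive weights $\mu$ and $d$ is the $L_1(\mu)$ distance. We use $d$ on the whole cube $Q=[0,1]^\Omega$. Notation $\|\cdot\|$ always means a Hilbert norm. On $\R^\Omega$ it is the $L_2(\mu)$ norm, so
\[
\|x-y\|^2=d(x,y)\qquad\forall x,y\in\{0,1\}^\Omega .
\]
For $z,z'\in Q$ let $E(z,z')\subseteq\Omega\times[0,1]$ be the region between the graphs of $z$ and $z'$. Then $\area E(z,z')=d(z,z')$, where area is the product of $\mu$ and Lebesgue measure. We write $B(x,\Delta)=\{y\in X:d(x,y)\le\Delta\}$.

All constants in $O(\cdot)$ are absolute. Throughout, $T$ is a sufficiently large integer and $L=\ln T$. All our maps into $\ell_2$ take values in a finite-dimensional subspace.

\subsection{Facts about Hilbert space}

The {\em width} of a compact set $S$ is $w(S)=\E\max_{v\in S}\langle v,U\rangle$, where $U$ is a standard Gaussian vector. For finite $S$ we have $w(S)\le\sqrt{2\ln|S|}\cdot\max_{v\in S}\|v\|$. We will use the following results.

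\begin{itemize}
\item[(F1)] (Kirszbraun~\cite{Kir}) A $1$-Lipschitz map from a subset of a Hilbert space to a Hilbert space has a $1$-Lipschitz extension to the whole space.
\item[(F2)] (Johnson--Lindenstrauss~\cite{JL}) For $m\ge1$, any $e^m$ points of $\ell_2$ can be mapped into $\R^q$, $q=\Theta(m)$, so that each distance is multiplied by a factor in $[1,2]$.
\item[(F3)] (Sudakov--Fernique, see~\cite{Ver}) If $f$ is $D$-Lipschitz then $w(f(S))\le D\,w(S)$.
\item[(F4)] (Matrix deviation~\cite{LMPV}) If $G$ is a standard Gaussian matrix with $k$ rows then
$\E\max_{v\in S}\bigl|\|Gv\|-\sqrt k\|v\|\bigr|=O\bigl(\E\max_{v\in S}|\langle v,U\rangle|\bigr)$.
\item[(F5)] (Urysohn, see~\cite{Pisier}) If $S\subset\R^q$ is compact and $\calB\subset\R^q$ is a Euclidean ball then $\vol S/\vol\calB\le(w(S)/w(\calB))^q$.
\item[(F6)] (Poincar\'e) If $v$ is uniform in a ball of radius $R$ in $\R^q$ and $\varphi$ is a Lipschitz map into $\ell_2$, then $\E\|\varphi(v)-\E\varphi(v)\|^2\le\frac{R^2}q\E\|\nabla\varphi(v)\|^2_{\rm HS}$. (The uniform measure on the unit ball is a projection of that on the sphere $S^{q+1}$, whose spectral gap is $q+1$.)
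\end{itemize}

Let $\kappa$ be a map into $\ell_2$ with $\langle\kappa(u),\kappa(v)\rangle=e^{-\|u-v\|^2/2}$, and denote $\kappa_s(u)=s\,\kappa(u/s)$. Then
\begin{equation}\label{eq:kappa}
\|\kappa_s(u)\|=s,\qquad\tfrac12\min\{\|u-v\|,s\}\le\|\kappa_s(u)-\kappa_s(v)\|\le\|u-v\| .
\end{equation}

\subsection{Hierarchical partitions}

Mendel and Naor~\cite{MN07} proved that every $n$-point metric space has a subset of size at least $n^{1-\delta}$ carrying an ultrametric $d'$ with $d\le d'\le O(1/\delta)\,d$. Take $\delta=T^{-3}$, denote $s_t=T^{7t}$, and consider the equivalence relations $d'(x,y)\le s_t$. This gives the following.

\begin{theorem}[\cite{MN07}]\label{th:MN}
Every $n$-point metric space has a subset of size at least $n^{1-1/T^3}$ with partitions $\{\calP_t\}_{t\in\mathbb Z}$ such that $\calP_t$ refines $\calP_{t+1}$, parts of $\calP_t$ have diameter at most $s_t$, and distinct parts of $\calP_t$ are at distance at least $3T^3s_{t-1}$.
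\end{theorem}

We write $P_t(x)$ for the part of $\calP_t$ containing $x$. Maps built for different ranges of scales will be combined by the next lemma.

\begin{lemma}\label{lemma:glue}
Let $\alpha_0,\ldots,\alpha_{I+1}>0$ satisfy $\alpha_{i+1}\ge2\alpha_i$, and let $D\ge1$. Let $h_0,\ldots,h_{I-1}:Y\to\ell_2$ be $D$-Lipschitz maps such that $\|h_i\|\le\alpha_{i+2}$, and $h_i(x)=h_i(y)$ whenever $d(x,y)\le\alpha_i$. Then $\bigoplus_ih_i$ is $6D$-Lipschitz.
\end{lemma}
\begin{proof}
Let $j$ be the largest index with $\alpha_j<d(x,y)$; if there is none then all terms vanish. Terms $i>j$ vanish, and terms $j-1,j$ contribute at most $2D\,d(x,y)$. The others contribute at most $\sum_{i\le j-2}2\alpha_{i+2}\le4\alpha_j\le4d(x,y)$.
\end{proof}

\section{Our construction}

In this section points may carry nonnegative weights, and $\omega(Y)$ denotes the total weight of $Y$.

\subsection{From small width to a small Lipschitz constant}

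\begin{lemma}\label{lemma:hash}
Let $h:X\to\ell_2$, and let $a>0$ and $A\ge16$ be such that $X$ and $h(X)$ have diameter at most $aA$. Suppose that $w(h(B(x,\Delta)))\le W\Delta$ for all $x\in X$ and $\Delta\ge a$. Then for every real $k>0$ there is $Y\subseteq X$ with $\omega(Y)\ge A^{-2k}\omega(X)$ and
\[
\|h(x)-h(y)\|\le O\Bigl(1+W\sqrt{\tfrac{\ln\ln A}k}\Bigr)\cdot\max\{d(x,y),a\}\qquad\forall x,y\in Y.
\]
\end{lemma}
\begin{proof}
For $x\in X$ and $0\le j\le\lceil\log_2A\rceil$ define
\[
S_x=\Bigl\{\tfrac{h(y)-h(x)}{\max\{d(x,y),a\}}:y\in X\Bigr\},\qquad
\xi_j=\max_{y\in B(x,2^ja)}\frac{|\langle h(y)-h(x),U\rangle|}{2^ja}.
\]
We have $\E\xi_j\le2W$. Since $\|v\|=\sqrt{\pi/2}\,\E|\langle v,U\rangle|$, it follows that $\xi_j$ is an $O(W)$-Lipschitz function of $U$. Gaussian concentration then gives
\[
\E\max_{v\in S_x}|\langle v,U\rangle|\le2\,\E\max_j\xi_j\le W',\qquad W'=O(W\sqrt{\ln\ln A}).
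\]
In particular $\|v\|=O(W')$ for all $v\in S_x$, so for $k<1$ we can take $Y=X$.

Otherwise round $k$ down to an integer, and let $G$ be a Gaussian matrix with $k$ rows. Fix $x_0\in X$. By (F4) and Markov's inequality, each $x$ satisfies both
\[
\sqrt k\|v\|\le\|Gv\|+O(W')\quad\forall v\in S_x
\qquad\text{and}\qquad
\|G(h(x)-h(x_0))\|\le2\sqrt k\,aA
\]
with probability at least $\frac12$. Fix $G$ for which such points carry at least half of the weight. A ball of radius $2\sqrt k\,aA$ in $\R^k$ can be covered by $(5A)^k$ balls of radius $\sqrt k\,a$. Hence such points include a set $Y$ with $\omega(Y)\ge\frac12(5A)^{-k}\omega(X)\ge A^{-2k}\omega(X)$ whose image under $Gh$ lies in one small ball. For $x,y\in Y$ the corresponding $v\in S_x$ has $\|Gv\|\le2\sqrt k$, and so $\|v\|\le2+O(W'/\sqrt k)$.
\end{proof}

\subsection{Embeddings of small width}

The next two theorems are proved in Section~\ref{sec:proof}. In both of them $X\subseteq\{0,1\}^\Omega$ has diameter at most $\Phi$, where $\Phi\ge4$. The first one deals with a single scale.

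\begin{theorem}\label{th:g}
Suppose that $|X|\le e^m$ with $m\ge1$, and let $\lambda\ge1/\Phi$. There is a map $g:X\to L_2(\mu)$ such that for all $x,y\in X$
\[
\|g(x)-g(y)\|^2\le5d(x,y),\qquad\|g(x)-x\|^2\le\frac{200m}\lambda,\qquad w(g(B(x,1)))=O(\sqrt{\lambda\ln\Phi}).
\]
\end{theorem}

The second one deals with all scales together, and defines the embedding on the whole cube $Q$. Denote $Q_\rho=\{z\in Q:d(z,X)\le\rho\}$ and $C_1=3\cdot10^5$.

\begin{theorem}\label{th:H}
Suppose that $|X|\le e^M$ with $M\ge\ln\Phi$, and let $1\le\rho\le\Phi$. There is a map $H:Q\to\ell_2$ with $\|H\|=O(\Phi^2)$ and the following properties.

\noindent{\rm(a)} $H$ is $O(\sqrt M)$-Lipschitz on $(Q_\rho,d)$.

\noindent{\rm(b)} Let $x,y\in X$ with $d(x,y)\ge C_1\rho$. If $d(z,x)\le\rho$ and $d(z',y)\le\rho$ then $\|H(z)-H(z')\|\ge d(x,y)$.

\noindent{\rm(c)} Let $z\in Q_\rho$, let $S\subset Q$ be finite, let $K\subseteq\Omega\times[0,1]$ be measurable, and let $\ell,\ell'\ge1$. Suppose that $d(z,z')\le\ell$ and $\area(E(z,z')\setminus K)\le\ell'$ for all $z'\in S$. Then
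\[
w(H(S))=O\Bigl(\sqrt{M\ell\bigl(\ell\ln(1+\area K)+\ell'\ln\Phi\bigr)}+\ell\sqrt{\ln\Phi\cdot\ln|S|}\Bigr).
\]
\end{theorem}

In particular, taking $K=\varnothing$ and $\ell'=\ell$ in (c) gives
\begin{equation}\label{eq:plain}
w(H(S))=O(\ell\sqrt{M\ln\Phi})\qquad\text{if }|S|\le e^M .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:aspect}]
Scale $X$ so that its least distance is $C_1$. Apply Theorem~\ref{th:H} with $\rho=1$, $\Phi=C_1\Lambda$ and $M=\max\{\ln n,\ln\Phi\}$. Parts (a) and (b) give
\begin{equation}\label{eq:whole}
c_2(X)=O(\sqrt{\ln n+\ln\Lambda}).
\end{equation}
This suffices if $n\le\Phi$. Otherwise, by~\eqref{eq:plain} we can apply Lemma~\ref{lemma:hash} to $H$ with unit weights, $a=1$, $A=O(\Phi^2)$, $W=O(\sqrt{\ln n\ln\Phi})$ and $k=\frac{\eps\ln n}{2\ln A}$.
\end{proof}

\subsection{Procedure ${\tt Embed}(X)$ for one block}

\begin{definition}
A {\em block} with parameter $M\ge T^3$ is a set $X\subseteq\{0,1\}^\Omega$ of size at most $e^M$ and diameter at most $\Phi=T^{21T}$, partitioned into {\em cells}. Each cell must have size at most $e^{M/T}$ and diameter at most $T^7$, and distinct cells must be at distance at least $T^3$.
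\end{definition}

\begin{theorem}\label{th:block}
Every weighted block $X$ has a subset $Y$ with $\omega(Y)\ge e^{-O(LM/T^3)}\omega(X)$ and an $O(LT^{5/2})$-Lipschitz map $h:Y\to\ell_2$ such that

\noindent{\rm(a)} $h(x)=h(y)$ if $d(x,y)\le1$;

\noindent{\rm(b)} $\|h(x)-h(y)\|\ge d(x,y)$ if $x$ and $y$ lie in distinct cells.
\end{theorem}

Denote $k=M/T^3\ge1$ and $\rho=1600T^2$, and let $H$ be given by Theorem~\ref{th:H}.

We first put Euclidean coordinates on each cell $V$. Apply Theorem~\ref{th:g} to $V$ with $m=M/T$, $\lambda=k$ and diameter bound $T^7$. Compose the resulting map $g$ with the map from (F2) to get $f:V\to\R^q$, where $q=\Theta(M/T)$ is the same for all cells. The map $f(x)\mapsto g(x)$ is $1$-Lipschitz. Extend it by (F1) and clip all coordinates to $[0,1]$. This gives a $1$-Lipschitz map $\Gamma:\R^q\to(Q,\|\cdot\|)$. Using (F3), for all $x,y\in V$ we have
\begin{equation}\label{eq:chart}
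\|f(x)-f(y)\|^2\le20d(x,y),\qquad\|\Gamma(f(x))-x\|\le15T,\qquad w(f(B(x,1)))=O(\sqrt{kL}).
\end{equation}
We omit the cell from the notation for $f$ and $\Gamma$.

To return from $L_2(\mu)$ to $L_1(\mu)$ we apply $\psi(t)=3t^2-2t^3$ to each coordinate. Let $t,t'\in[0,1]$, $e\in\{0,1\}$ and $a=|t-e|$. Since $\psi'(t)=6t(1-t)$ and $|\psi''|\le6$ on $[0,1]$, we have
\begin{subequations}
\begin{gather}
|\psi(t)-e|\le3a^2,\qquad|\psi'(t)|\le6a,\label{eq:psi:a}\\
|\psi(t')-\psi(t)|\;\le\;6a|t'-t|+3|t'-t|^2\;\le\;3a^2+6|t'-t|^2.\label{eq:psi:b}
\end{gather}
\end{subequations}
Let $\calB\subset\R^q$ be the ball of radius $T$ around the origin. For $x\in X$ and $v\in\calB$ define
\[
u_x(v)=\Gamma(f(x)+v),\qquad z_x(v)=\psi(u_x(v)),\qquad\bar h(x)=\E_v\,H(z_x(v)),
\]
where the expectation is over uniform $v\in\calB$. By~\eqref{eq:chart} and~\eqref{eq:psi:a},
\begin{equation}\label{eq:near}
\|u_x(v)-x\|\le16T,\qquad d(z_x(v),x)\le768T^2\le\rho/2 .
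\end{equation}

\begin{lemma}\label{lemma:hbar}
Let $x$ be a point of a cell $V$.

\noindent{\rm(a)} $w(\bar h(B(x,\Delta)))=O(\sqrt{MTL}\cdot\Delta)$ for all $\Delta\ge\rho$.

\noindent{\rm(b)} $w(\bar h(V\cap B(x,\Delta)))=O(T\sqrt{ML}\cdot\Delta)$ for all $\Delta\ge1$.

\noindent{\rm(c)} $\E_v\|H(z_x(v))-\bar h(x)\|^2\le C_2T^5$ for an absolute constant $C_2$.
\end{lemma}
\begin{proof}
Note that $\ln\Phi=O(TL)$. By Jensen's inequality it suffices to prove (a) and (b) for the map $y\mapsto H(z_y(v))$ with a fixed $v$, which we omit from the notation.

\smallskip\noindent{\bf(a)} For $y\in B(x,\Delta)$ we have $d(z_x,z_y)\le2\Delta$ by~\eqref{eq:near}. Now apply~\eqref{eq:plain}.

\smallskip\noindent{\bf(b)} Denote $a(c)=|u_x(c)-x(c)|$ for $c\in\Omega$, and let
\[
K=\{(c,\theta)\in\Omega\times[0,1]:|\theta-z_x(c)|\le3a(c)^2\}.
\]
Then $\area K\le6\|a\|^2=O(T^2)$. For $y\in V\cap B(x,\Delta)$ we have $\|u_y-u_x\|^2\le20\Delta$. The two bounds in~\eqref{eq:psi:b} give, respectively,
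\[
d(z_x,z_y)\le6\cdot16T\sqrt{20\Delta}+60\Delta=O(T\Delta),\qquad\area(E(z_x,z_y)\setminus K)\le120\Delta .
\]
Apply Theorem~\ref{th:H}(c) with $\ell=O(T\Delta)$, $\ell'=120\Delta$ and $\ln|S|\le M/T$. Both of its terms are $O(T\sqrt{ML}\cdot\Delta)$.

\smallskip\noindent{\bf(c)} Extend $H$ to $\R^\Omega$ by clipping the coordinates. It is then $O(\sqrt M)$-Lipschitz on the $L_1(\mu)$-ball of radius $\rho$ around $x$. By~\eqref{eq:near} we may mollify $H$ and pass to the limit at the end, so assume that $H$ is smooth.

Consider a point $v$ at which $u_x$ is differentiable, and let $u=u_x(v)$. The derivative of $H$ at $\psi(u)$ maps the indicator $\mathbf 1_c$ of $c\in\Omega$ to a vector of norm $O(\sqrt M)\mu(c)$. The functions $\mathbf 1_c/\sqrt{\mu(c)}$ form an orthonormal basis of $L_2(\mu)$. Therefore, by~\eqref{eq:psi:a} and~\eqref{eq:near},
\[
\|\nabla(H\circ\psi)(u)\|^2_{\rm HS}\le O(M)\sum_c\mu(c)\,\psi'(u(c))^2=O(MT^2).
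\]
The derivative of $u_x$ has operator norm at most $1$, so the same bound holds for the derivative of $v\mapsto H(z_x(v))$. By (F6) the variance is at most $\frac{T^2}q\cdot O(MT^2)=O(T^5)$.
\end{proof}

We can now state the procedure.

\medskip\noindent
\fbox{\parbox{0.97\textwidth}{
{\bf Procedure} ${\tt Embed}(X)$.
\begin{enumerate}
\item Apply Lemma~\ref{lemma:hash} to $\bar h$ on $X$ with parameters $(a,A,k)$ set to $(\rho,\Phi^3,M/T^4)$.
\item In each cell, apply Lemma~\ref{lemma:hash} to $\bar h$ on the remaining points with parameters $(1,T^{10},M/T^3)$.
\item For each cell $V$ sample an infinite sequence of independent uniform points of $f(V)+\calB$. For $x\in V$ let $p(x)$ be the first of them that lies in $f(B(x,1))+\calB$, and set $h(x)=H(\psi(\Gamma(p(x))))$.
\item Let $Y$ consist of the points $x$ that remain after line 2 and satisfy $p(x)\in f(x)+\calB$ and $\|h(x)-\bar h(x)\|^2\le2C_2T^5$. Return $Y$ and $h$.
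\end{enumerate}
}}
\medskip

\begin{proof}[Proof of Theorem~\ref{th:block}]
By Lemma~\ref{lemma:hbar}(a), points that remain after line 1 satisfy
\[
\|\bar h(x)-\bar h(y)\|\le O(LT^{5/2})\max\{d(x,y),\rho\}.
\]
In particular, the image of the remaining part of each cell has diameter at most $T^{10}$, so line 2 is valid. Apply Lemma~\ref{lemma:hbar}(b), and recall that distinct cells are at distance at least $T^3\ge\rho$. We get that all points remaining after line 2 satisfy
\begin{equation}\label{eq:hbarLip}
\|\bar h(x)-\bar h(y)\|\le O(LT^{5/2})\max\{d(x,y),1\}.
\end{equation}
Each of the two lines keeps a fraction $e^{-O(Lk)}$ of the weight.

The point $p(x)$ is uniform in $f(B(x,1))+\calB$. We have $w(\calB)\ge T\sqrt q/2$, so (F5) and~\eqref{eq:chart} give
\[
\frac{\vol(f(B(x,1))+\calB)}{\vol\calB}\le\Bigl(1+\frac{O(\sqrt{kL})}{T\sqrt q}\Bigr)^q\le e^{O(\sqrt{kLq}/T)}=e^{O(k\sqrt L)} .
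\]
Thus $p(x)\in f(x)+\calB$ with probability at least $e^{-O(k\sqrt L)}$. Conditioned on this event, $p(x)-f(x)$ is uniform in $\calB$. By Lemma~\ref{lemma:hbar}(c), the second condition in line 4 then holds with probability at least $\frac12$. Hence for some outcome $\omega(Y)\ge e^{-O(Lk)}\omega(X)$.

Let $x,y\in Y$ with $d(x,y)\le1$. They lie in the same cell, and $p(x)\in f(x)+\calB\subseteq f(B(y,1))+\calB$. So $p(y)$ is sampled no later than $p(x)$. By symmetry $p(x)=p(y)$, which proves (a). If $d(x,y)>1$ then the Lipschitz bound follows from~\eqref{eq:hbarLip} and line 4. Finally, (b) follows from~\eqref{eq:near} and Theorem~\ref{th:H}(b), since $T^3\ge C_1\rho$.
\end{proof}

\subsection{Final construction}

\begin{proposition}\label{prop:bounded}
There are $\theta=O(L/T^3)$ and $D=O(LT^{5/2})$ with the following property. Every $n$-point set $X\subset L_1$ of aspect ratio at most $s_{T^3}$ has a subset $Y$ with $|Y|\ge n^{1-\theta}$ and $c_2(Y)\le D$. If $\ln n\le T^5$ then one can take $Y=X$.
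\end{proposition}
\begin{proof}
The last claim follows from~\eqref{eq:whole}, so assume that $\ln n>T^5$. Scale $X$ so that its least distance is $2s_T$, and pass to the subset given by Theorem~\ref{th:MN}. Let $I=T^2+2$. Then $\calP_t$ consists of singletons for $t\le T$, and has a single part for $t\ge IT$.

\para{Choosing the blocks} For a point $x$ and $0\le i\le I+1$, let $A_i$ be the least positive multiple of $T^3$ with $|P_{(i+1)T}(x)|\le e^{A_i}|P_{iT}(x)|$. Choose an integer $t_i\in[iT,(i+1)T)$ with
\[
|P_{t_i+1}(x)|\le e^{A_i/T}|P_{t_i}(x)| .
\]
We have $\sum_iA_i\le\ln n+(I+2)T^3\le3\ln n$. So the number of possible sequences $(A_i,t_i)_i$ is at most $2^{3\ln n/T^3}\,T^{I+2}=n^{O(L/T^3)}$. Fix the most frequent sequence, and let $X'$ be the set of points that have it.

Fix $i<I$. Call the parts of $\calP_{t_i}$ that meet $X'$ {\em atoms}, and the parts of $\calP_{t_{i+1}+2}$ {\em roots}. Choose a representative in each atom, and write $x^{(i)}$ for the representative of the atom of $x$. Let $M_i=A_i+A_{i+1}+A_{i+2}$.

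Since $t_{i+1}+2\le(i+3)T$, every atom contains at least a fraction $e^{-M_i}$ of the points of its root. So a root contains at most $e^{M_i}$ atoms. Similarly, a part of $\calP_{t_i+1}$ contains at most $e^{M_i/T}$ atoms. Take $3s_{t_i}$ as the unit of length. The representatives in a root $R$ then form a block with parameter $M_i$, whose cells are given by $\calP_{t_i+1}$. (Its diameter is at most $s_{2T+1}\le T^{21T}$.)

\para{Choosing the subset} Start with $Y=X'$. For $i=0,\ldots,I-1$ and each root $R$, apply Theorem~\ref{th:block}, giving each representative a weight equal to the current number of points of $Y$ in its atom. Remove from $Y$ the atoms that were not selected. Let $h_{i,R}$ be the resulting map, expressed in the original units. Since $\sum_iM_i\le9\ln n$, at the end we have $|Y|\ge n^{1-O(L/T^3)}$.

\para{The embedding} For $x\in Y$ in root $R$ define
\[
h_i(x)=\kappa_{\beta_i}\bigl(h_{i,R}(x^{(i)})\bigr),\qquad\beta_i=s_{t_{i+1}+1}\le s_{t_{i+2}} .
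\]
If $x,y$ lie in distinct roots then $\|h_i(x)-h_i(y)\|\le2\beta_i\le d(x,y)$. Suppose that they lie in the same root, which is always the case if $d(x,y)\le s_{t_i}$. If $d(x,y)\le s_{t_i}$ then $d(x^{(i)},y^{(i)})\le3s_{t_i}$, and so $h_i(x)=h_i(y)$. Otherwise $d(x^{(i)},y^{(i)})\le3d(x,y)$. Thus $h_i$ is $O(LT^{5/2})$-Lipschitz. By Lemma~\ref{lemma:glue} with $\alpha_i=s_{t_i}$, so is $\bigoplus_ih_i$.

For distinct $x,y\in Y$ let $i$ be the largest index with $P_{t_i+1}(x)\ne P_{t_i+1}(y)$. It exists and is smaller than $I$. Then $d(x,y)\le\beta_i$, and $x^{(i)},y^{(i)}$ lie in distinct cells of one block. Moreover, $d(x^{(i)},y^{(i)})\ge d(x,y)-2s_{t_i}\ge d(x,y)/2$. Theorem~\ref{th:block}(b) and~\eqref{eq:kappa} give $\|h_i(x)-h_i(y)\|\ge d(x,y)/4$.
\end{proof}

The restriction on the aspect ratio is removed by the following lemma, proved in Appendix~\ref{sec:reduction}.

\begin{lemma}\label{lemma:reduction}
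Every $n$-point set $X\subset L_1$ has a subset $Y$ with $|Y|\ge n^{1-O(L/T^3)}$ and $c_2(Y)=O(LT^{5/2})$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Apply Lemma~\ref{lemma:reduction} with $T=\lceil C(\eps^{-1}\ln(2/\eps))^{1/3}\rceil$ for a large constant $C$. Then $|Y|\ge n^{1-\eps}$ and $c_2(Y)=O(\eps^{-5/6}\log^{11/6}(2/\eps))$.
\end{proof}

\section{Proof of Theorems~\ref{th:g} and~\ref{th:H}}\label{sec:proof}

Let $\Pi=(\Pi_1,\Pi_2,\ldots)$ be independent Poisson processes on $\Omega\times[0,1]$ with intensity $\area/\Phi$. For $z\in Q$ let $b_i(z)$ be the parity of the number of points of $\Pi_i$ below the graph of $z$. Then
\[
\Pr[b_i(z)\ne b_i(z')]=\tfrac12\bigl(1-e^{-2d(z,z')/\Phi}\bigr).
\]
This is at most $d(z,z')/\Phi$, and at least $0.4\,d(z,z')/\Phi$ if $d(z,z')\le\Phi$. For a {\em rate} $\lambda\ge1/\Phi$ define
\[
N=\lceil20\lambda\Phi\rceil\le21\lambda\Phi,\qquad\pi(z)=(b_1(z),\ldots,b_N(z)),\qquad\hat d(z,z')=\tfrac{5\Phi}N\Ham(\pi(z),\pi(z')),
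\]
where $\Ham$ is the Hamming distance. By the above and the Chernoff bound,
\begin{equation}\label{eq:sketch}
\E\,\hat d(z,z')\le5d(z,z')\quad\forall z,z'\in Q,\qquad\Pr[\hat d(x,y)<d(x,y)]\le e^{-\lambda d(x,y)}\quad\forall x,y\in X.
\end{equation}

\begin{definition}
A {\em decoder} of rate $\lambda$ and size $\alpha$ is a function $\Psi:\{0,1\}^N\to\ell_2$, chosen from a finite family depending on $\Pi$, such that $\|\Psi(b)-\Psi(b')\|^2\le\alpha\cdot\frac{5\Phi}N\Ham(b,b')$ for all $b,b'$. Its {\em average} is the map $z\mapsto\E\,\Psi(\pi(z))$ on $Q$.
\end{definition}

\subsection{Constructing a decoder}

The accuracy of our decoder depends on the local growth of $X$. For $z\in Q$ define
\[
Z_\lambda(z)=\sum_{y\in X}e^{-\lambda d(z,y)},\qquad r_\lambda(z)=\frac1\lambda\Bigl(1+\ln\frac{Z_{\lambda/2}(z)}{Z_\lambda(z)}\Bigr).
\]
The function $r_\lambda$ is $\frac32$-Lipschitz and at least $1/\lambda$. For $x\in X$ we have $r_\lambda(x)\le(1+\ln|X|)/\lambda$.

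\begin{lemma}\label{lemma:decode}
There is an $L_2(\mu)$-valued decoder $\Psi$ of rate $\lambda$ and size $1$ such that $\E\|\Psi(\pi(x))-x\|^2\le100\,r_\lambda(x)$ for all $x\in X$.
\end{lemma}
\begin{proof}
Write $r=r_\lambda$ and $B_x=B(x,2r(x))$. Points outside $B_x$ contribute at most $e^{-\lambda r(x)}Z_{\lambda/2}(x)=Z_\lambda(x)/e$ to $Z_\lambda(x)$. Hence $|B_x|\ge Z_\lambda(x)/2$.

Scan $X$ in nondecreasing order of $r$, and add $x$ to a set $P$ if $d(x,p)>4r(x)$ for all $p$ already in $P$. The balls $B_p$, $p\in P$, are disjoint. Every $x\in X$ has some $p\in P$ with $d(x,p)\le4r(x)$ and $r(p)\le r(x)$.

For $p\in P$ let $P(p)=\{p'\in P\setminus\{p\}:|B_{p'}|\ge|B_p|\}$. If $p'\in P(p)$ and $y\in B_{p'}$ then $d(p,y)\le\frac32d(p,p')$. Therefore
\[
\sum_{p'\in P(p)}e^{-\frac34\lambda d(p,p')}\le\sum_{p'\in P(p)}\frac1{|B_{p'}|}\sum_{y\in B_{p'}}e^{-\frac12\lambda d(p,y)}\le\frac{Z_{\lambda/2}(p)}{|B_p|}\le e^{\lambda r(p)} .
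\]
Let $s(p)$ be the largest value of $d(p,p')$ over $p'\in P(p)$ with $\hat d(p,p')<d(p,p')$, or $0$ if there is no such $p'$. By~\eqref{eq:sketch} and the last display, $\E e^{\lambda s(p)/4}\le1+e^{\lambda r(p)}\le e^{2\lambda r(p)}$. Thus $\E s(p)\le8r(p)$.

For all distinct $p,p'\in P$ we have $\|p-p'\|^2=d(p,p')\le\hat d(p,p')+s(p)+s(p')$. So, if $\{e_p\}$ is the standard basis of $\R^P$, the map
\[
\Bigl(\sqrt{5\Phi/N}\;\pi(p),\ \sqrt{s(p)}\;e_p\Bigr)\mapsto p
\]
is well defined and $1$-Lipschitz. Extend it by (F1), and let $\Psi(b)$ be its value at $(\sqrt{5\Phi/N}\,b,\,0)$. This function depends only on $(\pi(p))_{p\in P}$, so it is a decoder of size $1$. It satisfies $\|\Psi(\pi(p))-p\|^2\le s(p)$. For $x\in X$ and the corresponding $p\in P$, the triangle inequality through $\Psi(\pi(p))$ and $p$ gives
\[
\bigl(\E\|\Psi(\pi(x))-x\|^2\bigr)^{1/2}\le(\sqrt{20}+\sqrt8+2)\sqrt{r(x)}\le10\sqrt{r(x)}.\qedhere
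\]
\end{proof}

\subsection{The width of averaged decoders}

\begin{lemma}\label{lemma:width}
Let $F_1,\ldots,F_J$ be averages of decoders of rates $\lambda_1\le\ldots\le\lambda_J$ and sizes $\alpha_1,\ldots,\alpha_J$. Denote $F=\bigoplus_jF_j$ and $\Sigma=\sum_j\alpha_j\lambda_j$.

\noindent{\rm(a)} $F$ is $O(\sqrt\Sigma)$-Lipschitz on $(Q,d)$.

\noindent{\rm(b)} For any $z\in Q$ and $S,K,\ell,\ell'$ as in Theorem~\ref{th:H}(c),
\[
w(F(S))=O\Bigl(\sqrt{\Sigma\,\ell\bigl(\ell\ln(1+\area K)+\ell'\ln\Phi\bigr)}\Bigr).
\]
\end{lemma}
\begin{proof}
Let $\Psi_j,N_j,\pi_j$ correspond to $F_j$.

\smallskip\noindent{\bf(a)} The Hamming distance is an integer, so $\sqrt{\Ham}\le\Ham$. Hence
\[
\|F_j(z)-F_j(z')\|\le\sqrt{\tfrac{5\alpha_j\Phi}{N_j}}\cdot\tfrac{N_j\,d(z,z')}\Phi\le\sqrt{105\,\alpha_j\lambda_j}\;d(z,z').
\]

\noindent{\bf(b)} Let $U=(U_1,\ldots,U_J)$ be a standard Gaussian vector in the target of $F$, independent of $\Pi$. Let $z^*=z^*(U)\in S$ maximize $\langle F(z^*),U\rangle$. Denote
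\[
\beta_i=b_i(z^*)\oplus b_i(z),\qquad\xi_j=\Psi_j(\pi_j(z^*))-\Psi_j(\pi_j(z)).
\]
Then $w(F(S))=\sum_j\E\langle\xi_j,U_j\rangle$, and $\E\|\xi_j\|^2\le5\alpha_j\ell$ by~\eqref{eq:sketch}.

The vector $\xi_j$ is determined by $\mathcal G_j=(\Pi,\beta_{\le N_j},U_{<j})$. Let $I_j$ be the mutual information between $U_j$ and $\mathcal G_j$. A distribution with mean $v$ has relative entropy at least $\|v\|^2/2$ with respect to the standard Gaussian, so $\E\|\E[U_j\mid\mathcal G_j]\|^2\le2I_j$. Applying the Cauchy--Schwarz inequality twice, we get
\begin{equation}\label{eq:CS}
w(F(S))\le\sum_j\sqrt{10\,\alpha_j\ell\,I_j}\le\Bigl(210\,\Sigma\,\ell\,\Phi\sum_j\frac{I_j}{N_j}\Bigr)^{1/2}.
\end{equation}

Let $\Ent$ denote Shannon entropy, and set $\eta_j(N)=\frac1N\Ent(\beta_{\le N}\mid\Pi,U_{\le j})$. Given $U$, the pairs $(\Pi_i,\beta_i)$ are independent and identically distributed. By this symmetry,
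\[
\Ent(\beta_{i+1}\mid\beta_1,\ldots,\beta_i,\Pi,U_{\le j})\le\Ent(\beta_{i+1}\mid\beta_2,\ldots,\beta_i,\Pi,U_{\le j})=\Ent(\beta_i\mid\beta_{<i},\Pi,U_{\le j}).
\]
The chain rule now shows that $\eta_j(N)$ is nonincreasing in $N$. Since $U_j$ is independent of $(\Pi,U_{<j})$, we have $I_j/N_j=\eta_{j-1}(N_j)-\eta_j(N_j)$. As $N_1\le\ldots\le N_J$, summing over $j$ gives
\begin{equation}\label{eq:telescope}
\sum_j\frac{I_j}{N_j}\le\eta_0(N_1)\le\eta_0(1)\le\Ent(\beta_1\mid\Pi_1).
\end{equation}

Write $\beta_1=\beta'\oplus\beta''$, where $\beta'$ and $\beta''$ are the parities of $\Pi_1$ in $E(z,z^*)\cap K$ and in $E(z,z^*)\setminus K$. Then $\E\beta'\le\ell/\Phi$ and $\E\beta''\le\ell'/\Phi$. Also, $\beta'=0$ unless $\Pi_1$ meets $K$, which has probability at most $\area K/\Phi$.

For every $t\ge0$, a bit with mean $p$ has entropy at most $tp+\ln(1+e^{-t})\le tp+e^{-t}$. Apply this to $\beta''$ with $t=\ln\Phi$, and to $\beta'$ conditioned on $\Pi_1\cap K\ne\varnothing$ with $t=\ln(1+\area K)$. We obtain
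\[
\Phi\cdot\Ent(\beta_1\mid\Pi_1)\le\ell\ln(1+\area K)+\ell'\ln\Phi+2 .
\]
Since $\ell'\ln\Phi\ge1$, the claim follows from~\eqref{eq:CS} and~\eqref{eq:telescope}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:g}]
Let $g$ be the average of the decoder from Lemma~\ref{lemma:decode}. The first two bounds follow from Jensen's inequality, \eqref{eq:sketch} and $r_\lambda(x)\le2m/\lambda$. The third is Lemma~\ref{lemma:width}(b) with $\Sigma=\lambda$, $K=\varnothing$ and $\ell=\ell'=1$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:H}}

Denote $c_0=10^{-5}$, so that $C_1=3/c_0$. Let $\lambda_j=2^jM/\Phi$ for $j=0,\ldots,J$, where $J$ is the least index with $\lambda_J\ge M/\rho$. Note that $J=O(\ln\Phi)=O(M)$. Let $\pi_j$ be the sketch of rate $\lambda_j$, and let $\Psi_j$ be the decoder from Lemma~\ref{lemma:decode}. Define $O(1)$-Lipschitz functions on $Q$ by
\[
\sigma_0(z)=2\Phi,\qquad\sigma_j(z)=\tfrac4{c_0}\,r_{\lambda_{j-1}}(z)\quad(1\le j\le J).
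\]
Let $s$ range over the powers of $2$ in $[1,\Phi]$, and let $\tau_s(\sigma)$ be the length of $[s,2s]\cap[0,\sigma]$. Set
\[
G_{j,s}(z)=\E\,\kappa\bigl(\Psi_j(\pi_j(z))/\sqrt s\bigr),\qquad H(z)=20\bigoplus_{j,s}\tau_s(\sigma_j(z))\,G_{j,s}(z).
\]
Since $\|G_{j,s}\|\le1$, we have $\|H\|=O(\Phi\sqrt{J+1})=O(\Phi^2)$.

\para{Parts (a) and (c)} Fix $z\in Q_\rho$, and freeze the weights at $z$:
\[
F(z')=20\bigoplus_{j,s}\tau_s(\sigma_j(z))\,G_{j,s}(z').
\]
The intervals $[s,2s]$ have disjoint interiors, so $\sum_s|\tau_s(\sigma)-\tau_s(\sigma')|\le|\sigma-\sigma'|$. This gives
\begin{equation}\label{eq:freeze}
\|H(z')-F(z')\|\le O(\sqrt{\ln\Phi})\,d(z,z')\qquad\forall z'\in Q.
\end{equation}
The map $\kappa$ is $1$-Lipschitz and $\sum_s\tau_s(\sigma)^2/s\le\sigma$. Hence the $j$-th component of $F$ is the average of a decoder of rate $\lambda_j$ and size $400\,\sigma_j(z)$. The sum $\Sigma$ from Lemma~\ref{lemma:width} telescopes:
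\[
\frac\Sigma{400}=\sum_j\lambda_j\sigma_j(z)=2M+\frac8{c_0}\Bigl(J+\ln\frac{Z_{\lambda_0/2}(z)}{Z_{\lambda_J/2}(z)}\Bigr)=O(M).
\]
Here we used that $Z_{\lambda_0/2}(z)\le e^M$ and $Z_{\lambda_J/2}(z)\ge e^{-\lambda_J\rho/2}\ge e^{-M}$.

Part (a) now follows from~\eqref{eq:freeze} and Lemma~\ref{lemma:width}(a). For part (c) we use $w(H(S))\le w(F(S))+w((H-F)(S))$. The first term is bounded by Lemma~\ref{lemma:width}(b). By~\eqref{eq:freeze}, the second is $O(\ell\sqrt{\ln\Phi\cdot\ln|S|})$.

\para{Part (b)} Denote $\delta=d(x,y)$, so that $\rho\le c_0\delta/3$. Let $j$ be the least index with $\max\{r_{\lambda_j}(x),r_{\lambda_j}(y)\}\le c_0\delta$. It exists, because $r_{\lambda_J}\le2\rho$ on $X$.

We claim that $\sigma_j(z)\ge2\delta$, possibly after exchanging $(x,z)$ with $(y,z')$. For $j=0$ this is clear. For $j>0$ we may assume that $r_{\lambda_{j-1}}(x)>c_0\delta$, and then $r_{\lambda_{j-1}}(z)\ge c_0\delta-\frac32\rho\ge c_0\delta/2$.

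Let $s$ be the power of $2$ in $(\delta/2,\delta]$.	Then $\tau_s(\sigma_j(z))=s$ and $\tau_s(\sigma_j(z'))\in[0,s]$. The unit vectors $e_x=\kappa(x/\sqrt s)$ and $e_y=\kappa(y/\sqrt s)$ satisfy $\langle e_x,e_y\rangle\le e^{-1/2}<0.7$. By~\eqref{eq:sketch} and Lemma~\ref{lemma:decode},
\[
\|G_{j,s}(z)-e_x\|\le\frac{\E\|\Psi_j(\pi_j(z))-x\|}{\sqrt s}\le\frac{\sqrt{5\rho}+10\sqrt{c_0\delta}}{\sqrt{\delta/2}}\le0.1,
\]
and likewise $\|G_{j,s}(z')-e_y\|\le0.1$. So $\langle G_{j,s}(z),e_x\rangle\ge0.9$ and $\langle G_{j,s}(z'),e_x\rangle\le0.8$. The component $(j,s)$ alone gives $\|H(z)-H(z')\|\ge20\cdot0.1s\ge\delta$. \qed

\appendix

\section{Proof of Lemma~\ref{lemma:reduction}}\label{sec:reduction}

We follow the method of tree pruning and metric composition from~\cite{BBM,BLMN}. Let $\theta$ and $D$ be as in Proposition~\ref{prop:bounded}, where we may assume that $T^{-3}\le\theta\le\frac14$. Denote $p=1-2\theta$.

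\begin{lemma}\label{lemma:weighted}
Every finite weighted set $X\subset L_1$ of aspect ratio at most $s_{T^3}$ has a subset $Y$ with $c_2(Y)=O(D)$ and $\sum_{y\in Y}\omega(y)^p\ge\omega(X)^p$.
\end{lemma}
\begin{proof}
Let the weights be $\omega_1\ge\omega_2\ge\ldots$ with sum $1$. Denote $\delta=1-\omega_1$ and $n_0=\lfloor e^{T^5}\rfloor$.

Suppose that $j^{1-\theta}\omega_{j+1}^p\ge\delta$ for some $j\ge n_0$. Apply Proposition~\ref{prop:bounded} to points $2,\ldots,j+1$, and add point $1$ to the result. The sum of the $p$-th powers of the weights is at least $\omega_1+\delta=1$. Adding one point increases the distortion by at most a constant factor: map it to the image of its nearest neighbor, and record the distance between them in a new coordinate.

Otherwise $\omega_{j+1}\le\delta j^{-1-\theta}$ for all $j\ge n_0$, and so $\sum_{i>n_0}\omega_i\le2\delta n_0^{-\theta}/\theta\le\theta\delta/2$. Let $Y$ consist of the first $n_0$ points, or of all points if there are fewer. Then $c_2(Y)\le D$ by Proposition~\ref{prop:bounded}. For $i\ge2$ we have $\omega_i\le\frac12$ and hence $\omega_i^p\ge(1+\theta)\omega_i$. The sum is therefore at least $\omega_1+(1+\theta)(1-\theta/2)\delta\ge1$.
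\end{proof}

Now let $X$ be arbitrary, let $X_1$ be the subset given by Theorem~\ref{th:MN}, and denote $N=T^3$. Fix a residue $i$ modulo $N$. For every $t\equiv i$, let each part of $\calP_{t+1}$ independently choose one of its subparts in $\calP_t$, with probability proportional to size. Keep $x$ if $P_t(x)$ is chosen for all $t\equiv i$.

This event has probability $\prod_{t\equiv i}|P_t(x)|/|P_{t+1}(x)|$. The product of these probabilities over all residues $i$ is $1/|X_1|$, so their average is at least $|X_1|^{-1/N}$. Hence some residue $i$ and some outcome give a set $X_2$ with $|X_2|\ge|X_1|^{1-1/N}$.

From now on we restrict all parts to $X_2$ and consider only levels $t\equiv i$. Distinct parts of level $t$ now lie in distinct parts of level $t+1$, so they are at distance at least $3T^3s_t$. Choose a representative in each part. Inside a part $R$ of level $t+N$, the representatives of the level-$t$ parts have aspect ratio at most $s_N$.

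For each $R$ apply Lemma~\ref{lemma:weighted} to these representatives, weighted by the sizes of their parts. Let $h_R$ be a noncontracting $O(D)$-Lipschitz embedding of the selected ones. Let $Y$ be the set of points all of whose parts are selected. By induction on the level, each part $R$ contains at least $|R|^p$ points that are selected at all lower levels. Thus $|Y|\ge|X_2|^p\ge n^{1-O(L/T^3)}$.

For $x\in Y$ define $h_t(x)=\kappa_{s_{t+N}}(h_R(x'))$, where $R=P_{t+N}(x)$ and $x'$ represents $P_t(x)$. We take $t$ in a finite range that starts with singletons and ends with a single part. If $d(x,y)\le s_t$ then $P_t(x)=P_t(y)$, and whenever $P_t(x)=P_t(y)$ we have $h_t(x)=h_t(y)$. If $P_{t+N}(x)\ne P_{t+N}(y)$ then $\|h_t(x)-h_t(y)\|\le2s_{t+N}\le d(x,y)$.

In the remaining case $d(x',y')$ is within a factor $2$ of $d(x,y)$, and $d(x,y)\le s_{t+N}$. So~\eqref{eq:kappa} gives
\[
\tfrac14d(x,y)\le\|h_t(x)-h_t(y)\|\le O(D)\,d(x,y).
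\]
Every pair of distinct points falls into this case for one value of $t$. By Lemma~\ref{lemma:glue}, the map $\bigoplus_th_t$ is $O(D)$-Lipschitz. Hence $c_2(Y)=O(D)$. \qed

\end{document}
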